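# Local Max-Cut in smoothed polynomial time on every graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the FLIP algorithm for Max-Cut on an arbitrary $n$-vertex graph whose edge weights are independent, lie in $[-1,1]$, and have densities at most $\phi$. The best known bound on the number of steps was $\phi n^{O(\sqrt{\log n})}$. We prove two results.

1. Under a broad class of pivot rules, FLIP takes $\phi n^{O(1)}$ expected steps from the worst initial cut. The class includes the least-index, round-robin and random rules, and steepest ascent with gains compared to $O(\log n)$ significant bits. The result extends to Max-$k$-Cut, Max-2CSP and network coordination games with any fixed number $k$ of values.
2. With high probability, every improving sequence for Max-Cut has length at most $\phi n^{O(\log\log n)}$, whatever the pivot rule.

## 1. Introduction

FLIP starts from a cut of a weighted graph and repeatedly moves one vertex to the other side, as long as this increases the weight of the cut. Finding a local optimum is PLS-complete, and FLIP can take exponentially many steps [SY].

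In the smoothed model the graph is arbitrary, and the weights are independent random variables in $[-1,1]$ with densities at most $\phi$ (so $\phi\ge 1/2$). The following bounds were known. Each holds for all pivot rules.

* **Arbitrary graphs.** Etscheid and Röglin [ER] proved the bound $\phi n^{O(\log n)}$. Chen, Guo, Vlatakis-Gkaragkounis, Yannakakis and Zhang [CGVYZ] improved it to $\phi n^{O(\sqrt{\log n})}$.
* **Special graphs.** Polynomial bounds hold for logarithmic degree [ET, GGM], small arboricity [S], and complete graphs [ABPW]. For complete graphs the best bound is $O(\phi n^{7.83})$, due to Bibak, Carlson and Chandrasekaran [BCC].
* **More than two values.** The paper [BCC] gives a polynomial bound for Max-3-Cut on complete graphs, and a quasi-polynomial bound for Max-$k$-Cut on arbitrary graphs. For network coordination games on arbitrary graphs, the bound is $\phi(nk)^{O(k\log nk)}$ [BKM].

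The central question is whether a polynomial bound holds on arbitrary graphs. To our knowledge none was known for any pivot rule, or for any other algorithm that finds a local max-cut.

### 1.1 A polynomial bound for priority rules

Our first result holds in the following setting. There are $n$ variables with values in $[k]$, where $k\ge2$, and the objective is
$$\Phi(\sigma)=\sum_{e=1}^m X_e\,\chi_e(\sigma).$$
Each *constraint* $\chi_e$ is $\{0,1\}$-valued and has a scope of at most two variables. The weights $X_e$ are independent, lie in $[-1,1]$, and have densities at most $\phi$. This covers Max-$k$-Cut, Max-2SAT and Max-Dicut. With one constraint per payoff entry, it also covers network coordination games, whose pure Nash equilibria are the local optima of $\Phi$.

A *move* $(v,a,b)$ changes variable $v$ from $a$ to $b\neq a$. It is *available* if $\sigma(v)=a$. Its *gain* is the resulting change in $\Phi$. There are $N=nk(k-1)$ moves.

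Fix a power of two $L>N^2$, and let
$$\mathcal F=\{0\}\cup\{jL^\kappa:\ j,\kappa\in\mathbb Z,\ L\le j\le L^2\}.$$
Let $\operatorname{fl}(g)$ be the least element of $\mathcal F$ that is at least $g$. Thus $\operatorname{fl}(g)=0$ exactly when $g\le0$, and positive gains are rounded with relative error at most $1/L$.

**Definition.** A *priority rule* assigns to each finite sequence $h$ of moves a linear order $\prec_h$ on pairs (move, element of $\mathcal F$). After history $h$, FLIP makes the improving move whose pair (move, rounded gain) comes first in $\prec_h$.

We require the rule to have *bounded memory*. That is, for each $t\ge0$ and each nonempty set $M$ of moves, the histories $h$ of length $t$ give at most $L^{2|M|}$ different functions
$$w\ \longmapsto\ \prec_{hw}\text{ restricted to }M\times\mathcal F, \tag{1}$$
where $w$ ranges over the words over $M$ of length less than $L$.

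A *randomized* priority rule is a priority rule drawn independently of $X$.

Here are some examples. Ties are broken by a fixed order.

* The least-index rule, and steepest or shallowest ascent on rounded gains. There is only one function (1).
* A uniformly random improving move. Draw a random order for each time step. Again there is one function for each $t$.
* Round-robin. There are at most $N$ functions.
* The least recently or most recently moved variable. There are at most $|M|!$ functions.
* The least frequently moved variable. Only the order of the counts and their gaps truncated at $L$ matter, so there are at most $|M|!\,(L+1)^{|M|}$ functions.

**Theorem 1.** *For any deterministic or randomized priority rule, let $T$ be the maximum, over all initial configurations, of the number of steps of FLIP. Then $\mathbb E\,T\le \phi\, m\, L^{Ck^2}$, where $C$ is an absolute constant.*

Taking $L$ polynomial in $N$ gives $\mathbb E\,T\le\phi n^{O(1)}$ for Max-Cut on every graph, and likewise for Max-$k$-Cut for each fixed $k$. We do not optimize the exponent.

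### 1.2 A bound for all pivot rules

**Theorem 2.** *Let $G$ be any graph on $n\ge16$ vertices, and let $0<\delta<1$. With probability at least $1-\delta$, every improving sequence of flips for Max-Cut on $G$, from every initial cut, has length at most $\phi\,(n/\delta)^{O(\log\log n)}$.*

We do not prove a polynomial bound for all pivot rules. In particular, steepest ascent with infinitely precise comparisons is covered by Theorem 2 but not by Theorem 1.

### 1.3 Ideas

The proofs in [ER, ABPW, BCC, CGVYZ] take a union bound over sequences of moves. They pay a factor $n$ for each move, and gain a factor $\phi\epsilon$ for each independent linear form in the weights that must be smaller than $\epsilon$. On general graphs the rank can be much smaller than the length. We keep their device of combining moves of one vertex to cancel the vertices that do not move, but we change the accounting.

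For Theorem 1, we reveal the exact values of the small linear forms as they appear. A linearly dependent move can then be predicted, so the union bound pays only for the rank and the number of distinct moves.

For Theorem 2, we show that linear dependence between two parts of a slowly improving sequence forces mutual information between them. This uses a Kakeya-type estimate over a finite field. We then collect more mutual information than the sequence can contain.

Logarithms are to base 2, and implied constants are absolute. Both proofs use the following lemma.

**Lemma 3.** *Let $(W_v)$ be subspaces of $\mathbb K^m$, for any field $\mathbb K$, such that each coordinate is in the support of at most two of them. Then $\dim\sum_vW_v\ge\frac12\sum_v\dim W_v$.*

*Proof.* The dimension of a subspace is the number of coordinates that occur as the first nonzero coordinate of one of its vectors. Each such coordinate for $W_v$ is also one for the sum, and it is counted for at most two $v$. ∎

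## 2. Proof of Theorem 1

### 2.1 Adaptive queries

The next lemma is an adaptive version of a lemma in [ER].

**Lemma 4.** *Suppose a deterministic procedure queries vectors $\beta\in\mathbb Z^m$ and receives the exact values $\langle\beta,X\rangle$. Each query is a Borel function of the earlier answers. Then the probability that the queries have rank at least $r$ and all answers lie in $[-\epsilon,\epsilon]$ is at most $(2\phi\epsilon)^r$.*

*Proof.* Skip every query that depends linearly on earlier ones, since its answer can be computed. Stop after $r$ queries.

For an integer $r\times m$ matrix $B$ of rank $r$, let $R_B\subseteq[-\epsilon,\epsilon]^r$ be the set of answer sequences for which the queries are the rows of $B$. These sets are disjoint.

Some $r\times r$ minor of $B$ has absolute value at least 1. Conditioning on the weights outside that minor shows that $BX$ has density at most $\phi^r$. So the probability is at most
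$$\sum_B\Pr[BX\in R_B]\le\phi^r\sum_B\operatorname{vol}(R_B)\le(2\phi\epsilon)^r.\qquad∎$$

### 2.2 Learning an unknown offset

The variables that do not move add an unknown real offset to each gain. We show that the relevant information about this offset has a short description. We first need a variant of Goemans' lemma on geometric sequences (see [R]).

**Lemma 5.** *Let $w_1,\dots,w_h$, with $h\le L$, be integer vectors with entries in $[-L^2,L^2]$ that span a space of dimension at most $d$. Suppose a linear functional $f$ is nonzero on each $w_i$ and satisfies $|f(w_{i+1})|\le|f(w_i)|/L$ for all $i$. Then $h\le5d$.*

*Proof.* The $L^h$ sums $\sum a_iw_i$ with $a_i\in\{0,\dots,L-1\}$ have distinct values under $f$. They are integer vectors with entries in $[-L^4,L^4]$. A space of dimension at most $d$ projects injectively to some set of at most $d$ coordinates. Hence $L^h\le(2L^4+1)^d\le L^{5d}$. ∎

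Consider the following game. The data are a set $A\subseteq\{0,\pm1\}^m$ of affine dimension at most $D$, an affine function $g$, and a point $\alpha^0\in A$ with $0<g(\alpha^0)\le\epsilon$. A learner knows only $\epsilon$ and $L$.

The learner is shown, one at a time, at most $L$ numbers $y=g(\alpha)-g(\alpha^0)$ with $\alpha\in A$. Each time it must guess $\operatorname{fl}(g(\alpha))$. After a wrong guess it receives a *correction*, consisting of the right value and a digit in $[L]$ of our choice.

**Lemma 6.** *There is a deterministic learner that, with suitable digits, makes $O(D+1)$ wrong guesses.*

*Proof.* Put $\theta=-g(\alpha^0)$, so that $g(\alpha)=y-\theta$. The learner keeps an interval $J=[a,b)$ containing $\theta$, initially $[-\epsilon,0)$. It guesses $\operatorname{fl}(y-c)$, where $c$ is the midpoint of $J$.

Suppose the guess is wrong and the right value is $\tau$. There are two cases.

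* If the guess was too large, put $x=y-\tau$. Then $c<x\le\theta$. Replace $J$ by $[x,b)$.
* If the guess was too small, then $\tau>0$. Put $x=y-\tau^-$, where $\tau^-$ is the predecessor of $\tau$ in $\mathcal F$. Then $\theta<x\le c$. Replace $J$ by $[a,x)$.

Then divide $J$ into $L$ equal half-open parts, and keep the part containing $\theta$. The digit names this part.

Let $x_i$ be the number $x$ at the $i$-th mistake, let $J_i$ be the resulting interval, and put $\Delta_i=|x_{i+1}-x_i|$. Let $J_0$ be the initial interval. We claim that
$$0<|J_{i+1}|\le\Delta_i\le|J_{i-1}|.$$
The upper bound holds because $x_i,x_{i+1}\in J_{i-1}$. For the lower bound, if mistakes $i$ and $i+1$ fall in different cases, then $J_{i+1}$ lies between $x_i$ and $x_{i+1}$. If they fall in the same case, then half of $J_i$ lies between them. This proves the claim, and it follows that
$$\Delta_{i+3}\le|J_{i+2}|\le|J_{i+1}|/L\le\Delta_i/L. \tag{2}$$

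Define the *exponent* of a positive number to be the integer $\kappa$ for which it lies in $(L^{\kappa+1},L^{\kappa+2}]$. Let $\mathcal E$ be the set of exponents of the positive values $g(\alpha)$ that occur in the game. Take one value for each exponent, sort these values, and keep every second one. Lemma 5, applied to the corresponding vectors $(\alpha,1)$, gives $|\mathcal E|\le10(D+1)$.

Each $x_i$ has the form $g(\alpha_i)-g(\alpha^0)-j_iL^{\kappa_i}$, where either $j_i=0$, or $L\le j_i\le L^2$ and $\kappa_i\in\mathcal E$. So $x_i$ is the value of one fixed affine function at the vector
$$w_i=(\alpha_i,\ j_i\mathbf e_{\kappa_i})\in\mathbb Z^m\times\mathbb Z^{\mathcal E}.$$
The differences $w_{i+1}-w_i$ have entries in $[-L^2,L^2]$ and span a space of dimension at most $D+|\mathcal E|$. By (2), Lemma 5 applies to every third difference. Hence there are $O(D+1)$ mistakes. ∎

### 2.3 Slow stretches are unlikely

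By conditioning, we may assume that the priority rule is deterministic.

**Proposition 7.** *Fix an integer $b\ge0$ and a number $\epsilon\ge mk^{-n}$. Let $E_b$ be the event that, from some initial configuration, FLIP performs steps $bL+1,\dots,(b+1)L$ and gains at most $\epsilon$ in total during them. Then $\Pr[E_b]\le L^{O(k^2)}\phi\epsilon$.*

*Proof.* With probability at least $1-\phi\epsilon$, no move at any configuration has gain in $(0,\epsilon/(Nk^n)]$. Assume this. Since gains are at most $m$ and $Nk^{2n}\le L^{n+1}$, all rounded gains then belong to a fixed set of at most $L^4$ numbers.

Assume also that $E_b$ occurs, and fix a run that witnesses it. We will reconstruct part of this run from short advice and adaptive queries.

**Choosing a window.** Among the $L$ steps there is a dyadic interval $I$ in which more than a third of the distinct moves occur at least twice. To see this, write $s(I)$ for the number of distinct moves in $I$. If there were no such interval, every dyadic $I$ with halves $I_0,I_1$ would satisfy $s(I_0)+s(I_1)\le\frac43s(I)$. This would give
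$$L\le(4/3)^{\log L}N\le\sqrt L\,N<L.$$

Fix such a window $I$. Let $M$ be the set of its moves and $S$ the set of variables that they change.

**Decomposing gains.** During $I$, the gain of an available move $\mu\in M$ at configuration $\sigma$ is
$$c_\mu+\langle\alpha_\mu(\sigma),X\rangle .$$
Here $\alpha_\mu(\sigma)\in\{0,\pm1\}^m$ records the changes in the constraints whose scope lies in $S$. It is determined by $\mu$, $S$ and $\sigma|_S$, and we call it the *vector* of the move.

The term $c_\mu$ comes from the other constraints. Each of them involves at most one variable of $S$, and the variables outside $S$ are constant during $I$. Hence $c_{(v,a,a')}=f_v(a')-f_v(a)$ for some function $f_v$.

Call a step of $I$ *novel* if its vector is not in the affine hull of the vectors of the earlier occurrences of the same move in $I$. First occurrences are novel. Let $\alpha^0_\mu$ be the first vector of $\mu$, and let $D_\mu$ be the dimension of the affine hull of all its vectors in $I$. The number of novel steps is
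$$z=|M|+\sum_{\mu\in M}D_\mu .$$

**The decoder.** The advice consists of four items:

1. the position and length of $I$;
2. the times and moves of the novel steps;
3. the function (1) for $M$ and the history preceding $I$;
4. a list of corrections, each labelled by a time and a move.

Item 2 determines $M$, $S$ and the initial values on $S$. The decoder tracks $\sigma|_S$, and keeps one copy of the learner of Lemma 6 for each $\mu\in M$. It treats the steps of $I$ in order.

At a novel step it makes the listed move $\mu$. Unless this is the first occurrence of $\mu$, it queries $\alpha_\mu(\sigma)-\alpha^0_\mu$, where $\sigma$ is the configuration before the move.

At any other step, call $\mu\in M$ *recognized* if it is available and its current vector lies in the affine hull of the vectors of its earlier occurrences in $I$. For each recognized $\mu$, the decoder computes $\langle\alpha_\mu(\sigma)-\alpha^0_\mu,X\rangle$ from earlier answers by linearity. It shows this number to the learner for $\mu$, and applies a correction if item 4 lists one. It now knows the rounded gain of every recognized move. Using item 3, it makes the first improving move among the recognized ones.

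This is the move that FLIP made. Indeed, FLIP's move is recognized because the step is not novel, and it is first among all improving moves.

Finally, for each move $\mu=(v,a,a')$ that repeats in $I$, let $t<t'$ be its first two times. The decoder queries the sum $\beta$ of the vectors of all moves of $v$ at times in $[t,t')$. These moves return $v$ to $a$, so their terms $c_\mu$ cancel. Thus $\langle\beta,X\rangle$ is the sum of their gains and lies in $(0,\epsilon]$. In particular $\beta\ne0$.

If the advice is ever inconsistent, the decoder halts. So every advice string defines a procedure as in Lemma 4.

**Rank.** With the correct advice, all answers lie in $[-\epsilon,\epsilon]$, since a query at a novel step returns the difference of two gains in $(0,\epsilon]$.

Let $W_v$ be the span of the queries made for moves of $v$. It is supported on the constraints involving $v$. For each move $\mu\in M$ of $v$,
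$$\dim W_v\ge\max\big(D_\mu,\mathbf 1[\mu\text{ repeats}]\big)\ge\tfrac14\big(D_\mu+3\cdot\mathbf 1[\mu\text{ repeats}]\big).$$
Summing over $\mu$ and using the choice of $I$ gives $k^2\sum_v\dim W_v\ge z/4$. By Lemma 3, the queries have rank at least $z/(8k^2)$.

**Union bound.** By Lemma 6, item 4 needs only $\sum_\mu O(D_\mu+1)=O(z)$ corrections. Each has $L^{O(1)}$ possible values. By bounded memory, item 3 has at most $L^{2z}$ possible values once items 1 and 2 are fixed.

So for each $z$ there is a fixed family of $L^{O(z)}$ advice strings, independent of $X$, that suffices. Lemma 4 gives
$$\Pr[E_b]\le\phi\epsilon+\sum_{z\ge1}L^{O(z)}(2\phi\epsilon)^{\lceil z/(8k^2)\rceil}\le\phi\epsilon+\sum_{r\ge1}\big(L^{O(k^2)}\phi\epsilon\big)^r .$$
If the ratio of the last series is at most $1/2$, the claim follows by summing. Otherwise the claim is trivial. ∎

*Proof of Theorem 1.* Let $1\le q\le k^n$ be an integer and put $\epsilon=2m/q$. A run gains at most $m$ in total. So if $T\ge qL$, at least $q/2$ of the events $E_0,\dots,E_{q-1}$ occur. By Proposition 7 and Markov's inequality,
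$$\Pr[T\ge qL]\le L^{O(k^2)}\phi m/q .$$
Since $T<k^n$, we get $\mathbb E\,T\le L\big(1+\sum_{q\le k^n}\Pr[T\ge qL]\big)\le\phi mL^{O(k^2)}$. ∎

## 3. Proof of Theorem 2

Now $G=(V,E)$ has $n$ vertices and $m\ge1$ edges. We may assume that $n$ is large. In this section $L=2^K$ is the power of two in $[n^3,2n^3)$. We let $p>2n+1$ be a prime, chosen at the end, and put $\lambda=\log p$. Shannon entropy is denoted by $H$.

### 3.1 Linear dependence forces mutual information

We use the method of multiplicities of Dvir, Kopparty, Saraf and Sudan, which refines Dvir's polynomial method for the Kakeya problem [D]. The following facts about polynomials in $d$ variables over $\mathbb F_p$ are proved in [DKSS, §§2–3].

* **(a)** If $|B|\binom{M+d-1}{d}<\binom{\Delta+d}{d}$, some nonzero polynomial of degree at most $\Delta$ vanishes with multiplicity at least $M$ at each point of $B\subseteq\mathbb F_p^d$.
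* **(b)** A Hasse derivative of order $w$ lowers multiplicities by at most $w$. Restriction to a line does not lower them.
* **(c)** The multiplicities of a nonzero polynomial $P$, summed over $\mathbb F_p^d$, total at most $p^{d-1}\deg P$.

**Lemma 8.** *Let $B\subseteq\mathbb F_p^d$ have density $\nu$. Let $B^*(y)$ be the maximum of $|B\cap\ell|/p$ over all lines $\ell$ through $y$. Then the average of $B^*$ is at most $4\nu^{1/d}$.*

*Proof.* Fix $\eta>2\nu^{1/d}$. For large $M$, fact (a) gives a nonzero $P$ of degree less than $\eta pM$ that vanishes with multiplicity at least $2M$ on $B$.

Consider a line with at least $\eta p$ points of $B$. By (b), each Hasse derivative of $P$ of order less than $M$ has at least $\eta pM$ zeros on this line, counted with multiplicity. So it vanishes identically there.

Hence $P$ has multiplicity at least $M$ wherever $B^*\ge\eta$. By (c), such points have density at most $\eta$. So the average of $B^*$ is at most $2\eta$. Now let $\eta$ decrease to $2\nu^{1/d}$. ∎

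**Lemma 9.** *For each $y\in\mathbb F_p^m$, let $F(y)$ be an affine subspace of codimension less than $d$ containing $y$. Let $Y$ be uniform on $\mathbb F_p^m$, and given $Y$, let $Y'$ be uniform on $F(Y)$. Then $H(Y')\ge m\lambda-5d$.*

*Proof.* Adding unconstrained coordinates changes both sides equally, so assume $m\ge d$. Let $\Gamma$ be a uniformly random $d$-dimensional linear subspace, independent of $Y$. Let $w$ be a uniformly random nonzero vector of $\Gamma\cap(F(Y)-Y)$, and let $a$ be uniform in $\mathbb F_p$.

Given $Y$, symmetry shows that $w$ is uniform among the nonzero vectors of $F(Y)-Y$. So $Y+aw$ takes each value in $F(Y)$ with probability at least $1/(2|F(Y)|)$.

Let $B\subseteq\mathbb F_p^m$ have density $\nu$. Given the flat $\Pi=Y+\Gamma$, the point $Y$ is uniform in $\Pi$. Moreover $Y+aw$ is a uniform point on a line through $Y$ inside $\Pi$. Lemma 8 in $\Pi$, followed by Jensen's inequality, gives
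$$\Pr[Y'\in B]\le2\Pr[Y+aw\in B]\le8\,\mathbb E\Big[\big(|B\cap\Pi|/|\Pi|\big)^{1/d}\Big]\le8\nu^{1/d}.$$

The set $B_x=\{y:p^m\Pr[Y'=y]>2^x\}$ has density at most $2^{-x}$. Therefore
$$m\lambda-H(Y')\le\int_0^\infty\Pr[Y'\in B_x]\,dx\le\int_0^\infty\min(1,8\cdot2^{-x/d})\,dx<5d.\qquad∎$$

From now on $Y$ is uniform on $\mathbb F_p^E$. A *certificate* consists of a function $Z$ of $Y$ and subspaces $(U_v)_{v\in V}$ of $\mathbb F_p^E$, with two properties:

* $U_v$ is supported on the edges at $v$;
* $Z$ determines each $U_v$, and also $\langle\beta,Y\rangle$ for every $\beta\in U_v$.

The *merge* of two certificates has data $(Z^1,Z^2)$ and spaces $U^1_v+U^2_v$. Its *overlap* is $\sum_v\dim(U_v^1\cap U_v^2)$.

**Lemma 10.** *If $\sum_v(U^1_v+U^2_v)$ always has dimension less than $d$, then*
$$H(Z^1,Z^2)\le H(Z^1)+H(Z^2)-\tfrac\lambda2\,\mathbb E[\text{overlap}]+5d .$$

*Proof.* Put $U^i=\sum_vU^i_v$, and let $Y'$ be uniform on $Y+(U^1+U^2)^\perp$. This affine subspace is determined by $(Z^1,Z^2)$, and $Z^i$ determines $\langle\beta,Y'\rangle$ for all $\beta\in U^i$. Hence
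$$H(Y'\mid Z^1,Z^2)=\lambda\big(m-\mathbb E\dim(U^1+U^2)\big),\qquad H(Y'\mid Z^i)\le\lambda\big(m-\mathbb E\dim U^i\big).$$
Submodularity of entropy gives $H(Z^1,Y')+H(Z^2,Y')\ge H(Z^1,Z^2,Y')+H(Y')$. Combining these facts with Lemma 9,
$$H(Z^1)+H(Z^2)-H(Z^1,Z^2)\ge\lambda\,\mathbb E\dim(U^1\cap U^2)-5d .$$
Finally, $U^1\cap U^2$ contains $\sum_v(U^1_v\cap U^2_v)$. By Lemma 3, its dimension is at least half the overlap. ∎

### 3.2 Reduction to a finite field

A *walk* is an initial cut together with flips at times $0,\dots,L-1$. Let $\sigma_t\in\{\pm1\}^V$ be the cut just before flip $t$.

An *arc* of $v$ is a pair $a=(t,t')$ of consecutive flip times of $v$. Its vector $\beta_a\in\{0,\pm1\}^E$ has entry $\frac12(\sigma_t(u)-\sigma_{t'}(u))$ on each edge $uv$, and is zero on all other edges. The two flips of $a$ together gain $2\sigma_t(v)\langle\beta_a,X\rangle$.

Call a walk *proper* if $\beta_a\ne0$ for all its arcs. Improving walks are proper. Call $y\in\mathbb F_p^E$ *bad* if there is a proper walk with $\langle\beta_a,y\rangle\in\{-n,\dots,n\}\pmod p$ for every arc $a$.

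**Proposition 11.** *If the bad vectors have density $\nu>0$, then $\lambda=O\big(\log\log n\cdot\log(n\lambda/\nu)\big)$.*

*Proof of Theorem 2 from Proposition 11.* Let $f_e$ be the density of $X_e$. For $\tau>0$, let $g_e$ be the density of $\tau X_e \bmod 1$. By Parseval's identity,
$$\|g_e-1\|_2^2=\sum_{h\in\mathbb Z\setminus\{0\}}|\hat f_e(h\tau)|^2 .$$
Its average over $\tau\in[\Theta,2\Theta]$ is
$$\frac1\Theta\int_{\mathbb R}|\hat f_e(x)|^2\sum_{\substack{h\ge1\\ |x|/(2\Theta)\le h\le|x|/\Theta}}\frac1h\;dx\ \le\ \frac2\Theta\|f_e\|_2^2\ \le\ \frac{2\phi}\Theta .$$
Take $\Theta=2m\phi$, and fix $\tau\in[\Theta,2\Theta]$ with $\sum_e\|g_e-1\|_2^2\le1$. The joint density of $\tau X\bmod 1$ then has squared $L^2$ norm at most $3$.

The vector $y(X)=\lfloor p\tau X\rfloor\bmod p$ records which cube of side $1/p$ contains $\tau X\bmod 1$. By Cauchy–Schwarz, $y(X)$ is bad with probability at most $\sqrt{3\nu}$.

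Choose $p$ so that $\lambda$ is within 1 of $C_1\log\log n\cdot\log(n/\delta)$, where $C_1$ is a large constant. Proposition 11 then forces $\nu\le\delta^2/3$. So $y(X)$ is bad with probability at most $\delta$.

Put $\epsilon=1/(p\tau)$. Suppose some improving walk gains at most $\epsilon$ in total. Then each of its arcs satisfies
$$|\langle\beta_a,\lfloor p\tau X\rfloor\rangle|\le p\tau\epsilon+(n-1)=n,$$
so $y(X)$ is bad. Thus, with probability at least $1-\delta$, every $L$ consecutive improving flips gain more than $\epsilon$. In that case every improving sequence has length at most
$$L(m/\epsilon+1)\le L(4m^2\phi p+1)=\phi\,(n/\delta)^{O(\log\log n)}.\qquad∎$$

It remains to prove Proposition 11.

### 3.3 Eligible arcs

For $0\le j\le K$, a *$j$-block* is a dyadic interval of $2^j$ times. For $j<0$ we use the $0$-blocks, and for $j>K$ the single $K$-block.

The *level* $l(a)\in\{1,\dots,K\}$ of an arc is the least $j$ such that $a$ lies in a $j$-block. Consecutive arcs of a vertex have different levels, since otherwise their common endpoint would lie in both halves of one block.

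The *support* of an arc $a$ of $v$ is the set of neighbours $u$ with $\beta_a(uv)\ne0$. Each such $u$ flips inside $a$. Let $\operatorname{rad}(a)$ be the least $j\ge l(a)$ such that every $u$ in the support also flips outside $a$ within the $j$-block containing $a$. If there is no such $j$, put $\operatorname{rad}(a)=\infty$. A similar notion of radius is used in [CGVYZ].

For integers $j$ and $\omega\ge1$, call an arc $a$ of $v$ *$(j,\omega)$-eligible* if all of the following hold:

* $l(a)\le j$;
* each endpoint of $a$ is the only flip of $v$ in its $(j-\omega)$-block;
* $\omega=1$ or $\operatorname{rad}(a)\le j+\omega$.

Eligibility implies $j-\omega<l(a)\le j$. For a $j$-block $I$, let $A_v(I,j,\omega)$ be the span over $\mathbb F_p$ of the vectors of the $(j,\omega)$-eligible arcs of $v$ in $I$. Put
$$R_\omega=\frac1\omega\sum_{j\in\mathbb Z}\ \sum_{j\text{-blocks }I}\ \sum_v\dim A_v(I,j,\omega).$$
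Let $\Omega$ be the set of powers of two from $1$ to $4K$. Note that $|\Omega|=O(\log\log n)$.

**Lemma 12.** *Every proper walk satisfies $L=O\big(n^2+\sum_{\omega\in\Omega}(R_\omega+R_1+n)\big)$.*

*Proof.* There are at least $L-n$ arcs. At most $2n$ are the first or last arc of their vertex. At most $n^2$ have infinite radius, because for each pair $(v,u)$ at most one arc of $v$ contains all the flips of a vertex $u$ in its support.

Call an arc a *valley* if both adjacent arcs of its vertex have higher level, and a *peak* if both have lower level. A valley $a$ is $(l(a),1)$-eligible, and it is the only arc of its vertex in its $l(a)$-block. So there are at most $R_1$ valleys. Peaks and valleys alternate, so there are at most $R_1+n$ peaks.

Each remaining arc has finite radius, and its level $l$ lies strictly between the levels $l^-<l^+$ of its two adjacent arcs. Put $\rho=\max(l^+,\operatorname{rad}(a))$. The *class* of the arc is the $\omega\in\Omega$ with
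$$2(\rho-l^-)\le\omega<4(\rho-l^-).$$
The arc is $(j,\omega)$-eligible whenever
$$l\le j<l^-+\omega . \tag{3}$$
This range contains at least $\omega/2$ integers, including all those in $[l,\rho)$. We fix a class $\omega$ and count its arcs in two cases.

*Case 1: $\rho-l\ge l-l^-$.* Then $\rho-l>\omega/8$. Let $l\le j<\rho$, let $I$ be the $j$-block containing $a$, and let $v$ be the vertex of $a$.

If $j<l^+$, then $a$ is the first or last arc of $v$ in $I$. Otherwise $j<\operatorname{rad}(a)$, so some $u$ in the support has all its flips in $I$ inside $a$. Then $a$ is the only arc of $v$ in $I$ whose vector is nonzero on $uv$.

Therefore, if $x\ge1$ arcs arise in this way for a triple $(v,I,j)$, then
$$\dim A_v(I,j,\omega)\ge\max(1,x-2)\ge x/3 .$$
Each arc arises for more than $\omega/8$ values of $j$. So Case 1 contains at most $24R_\omega$ arcs.

*Case 2: $\rho-l<l-l^-$.* Then $l-l^->\omega/8$. Fix $(v,I,j)$, and consider the Case 2 arcs of $v$ in $I$ that satisfy (3).

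From each such arc, move along the arcs of $v$ in the direction of its higher neighbour, for as long as the next arc lies in $I$ and has higher level. This climb ends in one of three ways: at the first arc of $v$ in $I$ when moving left, at the last when moving right, or at a peak in $I$ with level in $(j-\omega,j]$.

Arcs whose climbs have the same end and direction lie in one monotone run of levels. Their intervals $(l^-,l]$ are thus disjoint subsets of $(j-\omega,j]$, so there are at most 8 of them. Hence the number of arcs under consideration is at most
$$16\dim A_v(I,j,\omega)+16\cdot\#\{\text{peaks of }v\text{ in }I\text{ with level in }(j-\omega,j]\}.$$
Here we used that the dimension is at least 1 if there is any such arc.

Now sum over $(v,I,j)$. Each Case 2 arc is counted at least $\omega/2$ times, and each peak $\omega$ times. So Case 2 contains at most $32(R_\omega+R_1+n)$ arcs. ∎

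### 3.4 Adding up the information

Suppose the bad vectors have density $\nu>0$. We use random translates to cover the whole space, a device also used in [EOT]. With positive probability, $O(m\lambda/\nu)$ random translates of the bad set cover $\mathbb F_p^E$. Fix such a set $\Xi$ of translations.

For every $y$, fix a shift $\xi(y)\in\Xi$ such that $y-\xi(y)$ is bad, and fix a proper walk witnessing this. Taking $y=Y$ makes the shift $\xi$, the walk and the numbers $R_\omega$ into functions of the uniform vector $Y$. Put $\Lambda=\log(n|\Xi|)$.

**Lemma 13.** *For every $\omega\ge1$, we have $\lambda\,(\mathbb E R_\omega-8m)\le O(L\Lambda)$.*

*Proof.* Fix a residue class modulo $\omega$. Let $j_0<j_1<\dots<j_q$ be consecutive members of it, where $j_0\le0<j_1$ and $j_{q-1}<K\le j_q$. Members of the class other than $j_1,\dots,j_q$ have no eligible arcs.

We build a certificate for each $j_s$-block, by induction on $s$. It will have two properties:

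* Its data determine the *transcript* of the block, meaning the vertex flipped at each time and its new side.
* Its space $U_v$ is spanned by vectors of arcs of $v$ inside the block.

For a single time, take the transcript as the data, and let all the spaces be zero.

**Side information.** Let $I$ be a $j$-block, where $j\in\{j_1,\dots,j_q\}$. Call its $(j-\omega)$-blocks *cells*. "Eligible" now means $(j,\omega)$-eligible. Let $\Sigma_I$ consist of:

* the shift $\xi$;
* the endpoints of each eligible arc $a$ in $I$, with the residue $\langle\beta_a,Y-\xi\rangle\in\{-n,\dots,n\}$;
* a *token* for each endpoint in $I$ of each arc with level in $(j-\omega,j+\omega]$. The token names the vertex of the arc, the cell containing the endpoint, and the sides of that vertex at the start and end of the cell.

*Claim.* For an eligible arc $a$ in $I$, the data $\Sigma_I$ and the transcripts of the two cells containing the endpoints of $a$ determine $\beta_a$ and $\langle\beta_a,Y\rangle$.

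To prove this, let $S^*$ be the set of vertices that have a token or flip in one of these two cells. If a vertex flips in at least two cells of $I$, it has a token in each of them. So for every $u\in S^*$ we know all the cells of $I$ in which $u$ flips, and its sides at their boundaries. Together with the two transcripts, this gives the side of $u$ at both endpoints of $a$.

It remains to show that the support of $a$ lies in $S^*$. If $\omega=1$, this holds because the two cells make up $I$. Otherwise $\operatorname{rad}(a)\le j+\omega$. So each $u$ in the support has an arc $b$ of level at most $j+\omega$ with exactly one endpoint inside $a$. If $l(b)>j-\omega$, that endpoint gives a token. If not, $b$ lies within one cell, and this cell contains an endpoint of $a$. In both cases $u\in S^*$.

Thus $\beta_a$ is determined. The residue and $\xi$ then give $\langle\beta_a,Y\rangle$. This proves the claim.

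**Construction.** Colour each cell red or blue, independently and uniformly, and independently of $Y$. For each colour do the following.

1. Merge the certificates of the cells of that colour along the dyadic tree inside $I$. Cells of the other colour contribute the empty certificate.
2. Append $\Sigma_I$ to the data. For each eligible arc of a vertex $v$ whose two end cells have this colour, add its vector to $U_v$. By the claim, the result is a certificate.

Then merge the red and blue certificates. This is the certificate of $I$.

Let $\mathsf O$ be the total overlap of all merges in the construction. Let $\mathsf B$ be the total increase of $\sum_v\dim U_v$ in all applications of step 2. Each certificate is used once, and the final one has $\sum_v\dim U_v\le2m$. Hence
$$\mathsf B\le\mathsf O+2m. \tag{4}$$

**The overlap is small.** Fix all the colours. The single-time transcripts have total entropy $O(L\log n)$.

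There are fewer than $L$ blocks $I$. Each arc is eligible for at most one $j_s$, and gives tokens for at most two. So the lists $\Sigma_I$ have $O(L)$ entries in total. Each entry can be encoded with $O(\Lambda)$ bits, and therefore $\sum_IH(\Sigma_I)=O(L\Lambda)$. Each $\Sigma_I$ is appended twice.

Each dyadic interval $I'$ of length at least 2 hosts at most three merges. It contains fewer than $|I'|$ arcs, so Lemma 10 applies to these merges with $d=|I'|$. The error terms total at most $15LK$.

Add up Lemma 10 over all merges, and use subadditivity when $\Sigma_I$ is appended. Since the final entropy is nonnegative,
$$\lambda\,\mathbb E\,\mathsf O=O(L\Lambda). \tag{5}$$
This remains true after averaging over the colours.

**The overlap is large.** Fix $I$, $j$ and $v$, and write $A=A_v(I,j,\omega)$. Condition on $Y$, on the colours used at earlier stages, and on the colours of the cells in which $v$ flips at least twice.

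All other cells have $U_v=0$. So the conditioning fixes the red and blue spaces $P$ and $P'$ for $v$ after step 1. The natural map from $A$ to $(A+P)/P\oplus(A+P')/P'$ has kernel inside $P\cap P'$. Hence
$$\dim A\le\dim\frac{A+P}{P}+\dim\frac{A+P'}{P'}+\dim(P\cap P'). \tag{6}$$

The two end cells of an eligible arc of $v$ are distinct, and each contains exactly one flip of $v$. Their colours are therefore still random, and both are red with probability $1/4$.

Choose eligible arcs whose vectors form a basis of $(A+P)/P$. Each is added to the red space with probability $1/4$. So step 2 increases the dimension of the red space by at least $\frac14\dim\big((A+P)/P\big)$ in expectation. The same holds for blue. Moreover, $v$ contributes at least $\dim(P\cap P')$ to the overlap of the red–blue merge.

Summing (6) and using (4), we obtain
$$\mathbb E\sum_{s=1}^q\sum_I\sum_v\dim A_v(I,j_s,\omega)\ \le\ 4\,\mathbb E\,\mathsf B+\mathbb E\,\mathsf O\ \le\ 5\,\mathbb E\,\mathsf O+8m .$$
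The average of the left side over the $\omega$ residue classes is $\mathbb ER_\omega$. The lemma now follows from (5). ∎

*Proof of Proposition 11.* Take expectations in Lemma 12. Since $L\ge n^3$ and $|\Omega|=O(\log\log n)$, some $\omega\in\Omega$ satisfies
$$\mathbb ER_\omega\ge cL/\log\log n\ge16m$$
for an absolute constant $c>0$. Lemma 13 then gives $\lambda=O(\Lambda\log\log n)$. Finally, $\Lambda=O(\log(n\lambda/\nu))$. ∎

This completes the proof of Theorem 2.
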